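\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Isotropic Jacobi fields on homogeneous manifolds]{Isotropic Jacobi fields on homogeneous Riemannian manifolds}
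\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a Riemannian symmetric space, every Jacobi field with two zeros is the restriction of a Killing vector field. Ziller conjectured in 1977 that a naturally reductive space with this property is locally symmetric. We prove that a simply-connected homogeneous Riemannian manifold has the property if and only if it is the product of a compact symmetric space and a manifold without conjugate points. We also show that a traceless (that is, unimodular) homogeneous Riemannian manifold without conjugate points is locally symmetric. Ziller's conjecture follows, and it holds for the whole traceless class, which includes the traceless cyclic manifolds. Among compact simply-connected Riemannian manifolds, the property characterizes the symmetric spaces with no assumption of homogeneity.
\end{abstract}
\maketitle

\section{Introduction}
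\label{intro}

Gadea, Gonz\'alez-D\'avila and Oubi\~na \cite{GadGonOub1,GadGonOub2} singled out the traceless cyclic homogeneous Riemannian manifolds because their Dirac operators have the same form as on a symmetric space. Naturally reductive spaces resemble symmetric spaces in another way, through their geodesics. Both families lie in the class of {\it traceless\/} homogeneous Riemannian manifolds, those on which a unimodular Lie group of isometries acts transitively. In the notation of Tricerri and Vanhecke \cite{TriVan}, these three classes correspond to homogeneous structures of types $\mathcal{S}_2$, $\mathcal{S}_3$ and $\mathcal{S}_2\oplus\mathcal{S}_3$. We shall see that, in the largest of them, one classical property of Jacobi fields separates the symmetric spaces from all the others.

A Jacobi field is called {\it isotropic\/} if it is the restriction of a Killing vector field which vanishes at some point of the geodesic. The property in question is the following:
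\begin{itemize}
\item[(J)] {\it Every Jacobi field $J$ such that $J(t_0)=0$ and $J(t_1)=0$, for some $t_0\neq t_1$, is isotropic.}
\end{itemize}
It says that conjugate points are entirely accounted for by isometries. On a homogeneous manifold, (J) holds whenever the isotropy action is variationally complete. Bott and Samelson \cite{BotSam} proved variational completeness for compact symmetric spaces and based on it their computation of the homology of the loop spaces.

The converse problem goes back to Chavel \cite{Cha1,Cha2}, who found non-isotropic Jacobi fields with two zeros on the two exceptional Berger spaces. Ziller \cite{Zil} then conjectured that {\it a naturally reductive space satisfying\/ {\rm (J)} is locally symmetric}. This was confirmed by Gonz\'alez-D\'avila and Salazar \cite{GonSal} in dimension at most five, by Gonz\'alez-D\'avila \cite{Gon} for compact $3$-symmetric spaces, and by Gonz\'alez-D\'avila and Naveira \cite{GonNav} for normal homogeneous spaces of positive curvature, in the last case under a weaker hypothesis proposed by Chavel. The closest general results known to us are those of Lytchak and Thorbergsson \cite{LytTho}, that variationally complete actions in nonnegative curvature are hyperpolar, and of Heintze, Palais, Terng and Thorbergsson \cite{HPTT}, that a compact homogeneous manifold with hyperpolar isotropy action is symmetric.

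We solve the problem without assuming natural reductivity or any curvature bound. The main results are these:
\begin{enumerate}
\item[(i)] {\it A simply-connected homogeneous Riemannian manifold satisfies\/ {\rm (J)} if and only if it is the product of a compact symmetric space and a manifold without conjugate points\/} (Theorem \ref{tmain}).
\item[(ii)] {\it A traceless homogeneous Riemannian manifold satisfying\/ {\rm (J)} is locally symmetric\/} (Theorem \ref{ttraceless}). In particular, Ziller's conjecture is true.
\item[(iii)] {\it A compact simply-connected Riemannian manifold, homogeneous or not, satisfies\/ {\rm (J)} if and only if it is symmetric\/} (Theorem \ref{tcompact}).
\end{enumerate}

Section \ref{sectwo} fixes the notation and collects some facts on Jacobi fields and trace forms. In Section \ref{secthr} we show that, under (J), an invariant Riemannian foliation with totally geodesic leaves is parallel.

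Section \ref{secfou} contains the central argument. We study the subspace of the tangent space spanned by the velocities of closed geodesics. The index form along a closed geodesic forces certain brackets to vanish (Proposition \ref{pbracket}). By following the way in which the conjugate point at the end of a period splits under perturbation, we find that the isotropy representation on this subspace is polar (Proposition \ref{ppolar}). In Section \ref{secfiv} these two facts produce an invariant foliation, and (i) follows.

In Section \ref{secsix} we prove (Theorem \ref{tnoconj}) that a traceless homogeneous Riemannian manifold without conjugate points is locally symmetric, and we deduce (ii). For nonpositive curvature, Theorem \ref{tnoconj} is due to Azencott and Wilson \cite{AzeWil}, and for nilpotent groups to O'Sullivan \cite{OSu}. Cyclic metric Lie groups from \cite{GadGonOub1} show that the trace condition cannot be omitted. Section \ref{secsev} gives the proof of (iii), and an example showing that homogeneity cannot be omitted in (i).

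\section{Preliminaries}
\label{sectwo}

All Riemannian manifolds $(M,g)$ will be connected and complete, and $n=\dim M$. Along a geodesic $\gamma$, a prime denotes the covariant derivative and $R$ the Jacobi operator, so the Jacobi equation is $J''+RJ=0$. For two Jacobi fields,
\[
\omega(J_1,J_2)=\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle
\]
is constant. The index form $I_T(Y,Y)=\int_0^T(|Y'|^2-\langle RY,Y\rangle)\,\rd t$ is taken on continuous, piecewise smooth fields vanishing at $0$ and $T$. By the Morse index theorem, the largest dimension of a subspace on which $I_T\leqslant 0$ is the number of conjugate times in $(0,T]$, counted with multiplicity. If $Y=\sum_i\varphi_iJ_i$, where the $J_i$ are Jacobi fields and $\varphi_i(0)=\varphi_i(T)=0$, integration by parts gives
\begin{equation}
\label{index}
I_T(Y,Y)=\int_0^T\Big(\Big|\sum_i\varphi_i'J_i\Big|^2+\sum_{i,j}\varphi_i'\varphi_j\,\omega(J_i,J_j)\Big)\rd t .
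\end{equation}
The next two lemmas are standard.

\begin{lemma}
\label{lflat}
Let $E$ be a parallel, $R$-invariant subbundle along a geodesic $\gamma\colon\mathbb{R}\to M$, with $R\geqslant 0$ on $E$. If no nonzero Jacobi field with values in $E$ has two zeros, then $R=0$ on $E$.
\end{lemma}
\begin{proof}
The index form is nonnegative on compactly supported sections of $E$. Apply it to $\varphi e$, where $e$ is a parallel unit section and $\varphi$ equals $1$ on $[-T,T]$ and decreases linearly to $0$ at $\pm 2T$. This gives $\int_{-T}^T\langle Re,e\rangle\,\rd t\leqslant 2/T$, and we let $T\to\infty$.
\end{proof}

\begin{lemma}
\label{lproduct}
Property {\rm (J)} passes to the universal covering, and a Riemannian product has it if and only if both factors do. Symmetric spaces and manifolds without conjugate points satisfy {\rm (J)}.
\end{lemma}
\begin{proof}
Killing fields lift to coverings, Jacobi fields on a product split, and the tangential part of a Killing field along a totally geodesic submanifold is Killing. This proves the first sentence. On a symmetric space $R$ is parallel, so a Jacobi field with $J(0)=0$ and a second zero has $J'(0)$ in the image of $R$. Thus $J'(0)$ is the image of $\gamma'(0)$ under a curvature endomorphism, and these endomorphisms belong to the isotropy algebra. Without conjugate points there is nothing to prove.
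\end{proof}

When $M$ is simply-connected and homogeneous, $G$ will denote the identity component of its isometry group and $K$ the isotropy subgroup at a point $o$. Then $K$ is compact and connected. Moreover, $G$ is the product of the corresponding groups of the de Rham factors \cite[Chapter VI, Theorem 3.5]{KobNom}, so these factors are homogeneous.

We fix a reductive decomposition $\fg=\fk\oplus\fm$, write $X^*$ for the Killing field defined by $X\in\fg$, and identify $\fm$ with $T_oM$. The Levi-Civita connection corresponds to the product $\frac12[x,y]_{\fm}+\rU(x,y)$ on $\fm$, where
\begin{equation}
\label{U}
2\langle \rU(x,y),z\rangle=\langle[z,x]_{\fm},y\rangle+\langle[z,y]_{\fm},x\rangle .
\end{equation}
For $W\in\fk$ and $v\in\fm$ we put $W\cdot v=[W,v]$. The stabilizer of $v$ is $K_v$, with Lie algebra $\fk_v$, and
\[
\nu_v=(\fk\cdot v)^\perp\subset\fm
\]
is the normal space of the orbit $K\cdot v$. Observe that $v\in\nu_v$, and that $x\in\nu_v$ if and only if $v\in\nu_x$.

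A vector of $\fm$, or a point of $M$, is {\it regular\/} if its $K$-orbit has maximal dimension. By the slice theorem, the nonregular elements form a closed, locally finite union of submanifolds of codimension at least two, so the regular set is open, dense and connected. If $x\in\fm$ is regular, $\fk_x$ acts trivially on $\nu_x$. For any $x$, the space $\nu_x$ meets every orbit, namely at the critical points of $\langle x,\cdot\rangle$. The representation is {\it polar\/} if $\fa=\nu_x$ satisfies $\fk\cdot\fa\perp\fa$ for a regular $x$.

Let $\Exp\colon\fm\to M$ be the Riemannian exponential map at $o$, and put $\gamma_v(t)=\Exp(tv)$. For $W\in\fk$, the Jacobi field $W^*$ along $\gamma_v$ has initial derivative $W\cdot v$. Hence (J) is equivalent to
\begin{equation}
\label{kernel}
\Ker\,\rd\Exp_v=\{W\cdot v\,:\,W\in\fk,\ W^*_{\Exp v}=0\},\qquad v\in\fm .
\end{equation}

Finally, recall from \cite[Section 3]{GadGonOub1} that the trace form of the torsion of the canonical connection $\nabla^c$ is $\eta^c(x)=-\tr\ad_x$, and that it vanishes if and only if the group is unimodular. Let $\xi$ be the $G$-invariant vector field dual to $\eta^c$.

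\begin{lemma}
\label{ltrace}
A simply-connected homogeneous Riemannian manifold is traceless if and only if $G$ is unimodular. Its de Rham factors are then traceless.
\end{lemma}
\begin{proof}
A vector field $Z$ which is invariant under a transitive group is parallel for the canonical connection $\nabla^c=\nabla^g+S$ of that group. So $\operatorname{div}Z=\sum_i\langle S_{e_i}e_i,Z\rangle$, for an orthonormal basis $\{e_i\}$, and this is the value on $Z$ of the corresponding trace form. Using $G$ we get $\operatorname{div}\xi=|\xi|^2$, while a unimodular transitive subgroup gives $\operatorname{div}\xi=0$. The remaining assertions are clear.
\end{proof}

\section{Invariant foliations}
\label{secthr}

In this section and the next one, $M=G/K$ is a simply-connected homogeneous Riemannian manifold satisfying (J).

\begin{proposition}
\label{pfoliation}
Let $\fm=\fp\oplus\fq$ be a $K$-invariant orthogonal decomposition such that
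\begin{equation}
\label{fol}
[\fq,\fq]_{\fm}\subset\fq,\qquad \rU(\fq,\fq)\subset\fq,\qquad \rU(\fp,\fp)\subset\fp .
\end{equation}
Then the $G$-invariant distributions determined by $\fp$ and $\fq$ are parallel.
\end{proposition}
\begin{proof}
The first two conditions say that $\fq$ defines a foliation with totally geodesic leaves, and the third one that this foliation is Riemannian. Let $\gamma$ be a geodesic in a leaf. The normal bundle $E$ of the leaf is parallel and $R$-invariant along $\gamma$. By O'Neill's formula \cite[9.29]{Bes},
\[
\langle RY,Y\rangle=|A_Y\gamma'|^2,\qquad Y\in E,
\]
where $A$ is the integrability tensor of the horizontal distribution.

The foliation is $G$-invariant, so a Killing field vanishing at one point of a leaf is tangent to that leaf. By (J), no nonzero Jacobi field in $E$ has two zeros. Lemma \ref{lflat} now gives $A=0$. Both distributions are thus integrable with totally geodesic leaves, and so they are parallel.
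\end{proof}

\begin{proposition}
\label{pirred}
Suppose that $M$ is de Rham irreducible and that the isotropy representation is polar, with no nonzero fixed vector. Then this representation is irreducible.
\end{proposition}
\begin{proof}
Let $\fq$ be an irreducible submodule of $\fm$ of least dimension, and put $\fp=\fq^\perp$. We first check that
\begin{equation}
\label{dadok}
\fk=\fk_y+\fk_z,\qquad y\in\fq,\quad z\in\fp,
\end{equation}
a property of polar representations due to Dadok \cite{Dad}.

Let $x=x_1+x_2\in\fq\oplus\fp$ be regular and $\fa=\nu_x$. Every regular $u\in\fa$ has $\nu_u=\fa$, and the $\fq$-component of $u$ lies in $\nu_u$. Hence the projection onto $\fq$ preserves $\fa$, and so it preserves $\fk\cdot x=\fa^\perp$. Given $W\in\fk$, there is therefore $W_1\in\fk$ with $W_1\cdot x=W\cdot x_1$. This shows that $\fk=\fk_{x_1}+\fk_{x_2}$. Next, $\fq=(\fa\cap\fq)\oplus\fk\cdot x_1$, and $\fk_{x_1}$ preserves both summands. Since $\fk\cdot\fa\perp\fa$, it annihilates $\fa\cap\fq$. Likewise $\fk_{x_2}$ annihilates $\fa\cap\fp$. As $y+z$ is conjugate to a vector of $\fa$, \eqref{dadok} follows.

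Because $K$ is connected, \eqref{dadok} means that $K_y$ has the same orbits as $K$ on $\fp$, and that $K_z$ has the same orbits as $K$ on $\fq$. The $\fp$-component of $\rU(y,y)$ is fixed by $K_y$, hence by $K$, and so it is zero. In the same way, $\rU(z,z)\in\fp$.

Define $\Phi_z\in\mathfrak{so}(\fq)$ by $\langle\Phi_zy_1,y_2\rangle=\langle[y_1,y_2]_{\fm},z\rangle$. It commutes with $K_z$, which acts irreducibly on $\fq$, so it is zero or invertible. If the equivariant map $z\mapsto\Phi_z$ were nonzero, it would be injective on some irreducible submodule $\fp_1\subset\fp$. For $0\neq y\in\fq$, the map $z\mapsto\Phi_zy$ would then embed $\fp_1$ in $y^\perp\cap\fq$, against the choice of $\fq$. Thus \eqref{fol} holds, and Proposition \ref{pfoliation} gives $\fp=0$.
\end{proof}

\section{Closed geodesics and the isotropy representation}
\label{secfou}

Consider the $K$-invariant set
\[
\cL=\{v\in\fm\,:\,\Exp v=o\}.
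\]
Let $v\in\cL$. The functions $\langle X^*,\gamma_v'\rangle$, $X\in\fg$, are constant and the Killing fields span $T_oM$, so $\gamma_v'(1)=v$. Therefore $\gamma_v$, and all Killing fields along it, have period $1$.

We begin with the case in which $K$ fixes all the closed geodesics through $o$.

\begin{proposition}
\label{pfixed}
If $\fk\cdot v=0$ for all $v\in\cL$, then $M$ has no conjugate points.
\end{proposition}
\begin{proof}
By \eqref{kernel}, no geodesic $\gamma_v$, $v\in\cL$, carries a point conjugate to $o$. According to \cite[Theorem 17.3]{Mil}, the loop space of $M$ has the homotopy type of a complex with one $0$-cell for each element of $\cL$ and no other cells. Since $M$ is simply-connected, $\cL=\{0\}$.

If $u$ is a critical point of $\Exp$, then \eqref{kernel} gives
\[
\dim K\cdot\Exp u<\dim K\cdot u=\dim K\cdot\Exp(\eps u)
\]
for small $\eps>0$. So $\Exp$ is a local diffeomorphism over the regular set of $M$.

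Suppose that $p=\Exp v\neq o$ is regular, and let $\sigma\colon[0,1]\to M$ be a minimizing geodesic from $p$ to $o$. A Killing field vanishing at $o$ and at an interior point of $\sigma$ vanishes along all of $\sigma$. Hence $\sigma(s)$ is regular for $s<1$. Lift $\sigma$ through $\Exp$ to a curve $v(s)$ with $v(0)=v$. By the Gauss lemma, $|v(s)|$ is Lipschitz with constant $d(o,p)$. So the lift stays bounded and exists on $[0,1)$. Its limit points as $s\to1$ belong to $\cL=\{0\}$, whence $|v|\leqslant d(o,p)$.

The vectors $v$ just considered are dense, because the noncritical points of $\Exp$ and the regular points of $M$ are dense. Thus all geodesics are minimizing.
\end{proof}

The next lemma uses the broken Jacobi fields tangent to the cycles of Bott and Samelson \cite{BotSam}.

\begin{lemma}
\label{lindex}
Let $0\neq v\in\fm$ and let $Y$ be a field along $\gamma_v|_{[0,T]}$ vanishing at both ends. Suppose that for each $t$ there is a Jacobi field $J$ with $J(0)\in\nu_v$ and $J(t)=Y(t)$. Then $I_T(Y,Y)\geqslant0$. If equality holds, $Y$ coincides piecewise with Jacobi fields vanishing at $0$.
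\end{lemma}
\begin{proof}
For a Jacobi field $J_1$ vanishing at $0$ and at some $t_1\in(0,T]$, let $\widehat J_1$ be equal to $J_1$ on $[0,t_1]$ and to zero afterwards. These fields span a space $\cN$ whose dimension is the number of conjugate times in $(0,T]$, with multiplicity. For any $Z$,
\[
I_T(\widehat J_1,Z)=\langle J_1'(t_1),Z(t_1)\rangle .
\]
In particular $I_T(\widehat J_1,\widehat J_2)=0$ when $t_2\leqslant t_1$, so $I_T$ vanishes on $\cN\times\cN$.

By (J), $J_1'(0)\in\fk\cdot v$. Hence $\omega(J,J_1)=0$ whenever $J(0)\in\nu_v$. Evaluating at $t_1$, we obtain $I_T(\cN,Y)=0$. If $I_T(Y,Y)\leqslant0$, then $I_T\leqslant0$ on $\cN+\mathbb{R}Y$, and the Morse index theorem forces $Y\in\cN$.
\end{proof}

\begin{proposition}
\label{pbracket}
Let $0\neq v\in\cL$. We have:
\begin{enumerate}
\item[{\rm (i)}] $\omega(x^*,y^*)=\langle[x,y]_{\fm},v\rangle=0$ along $\gamma_v$, for all $x,y\in\nu_v$.
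\item[{\rm (ii)}] If $X\in\fk\oplus\nu_v$ and $X^*$ has a zero on $\gamma_v$, then $X\in\fk$.
\end{enumerate}
\end{proposition}
\begin{proof}
The Killing equation gives $\omega(x^*,y^*)=-\langle[x^*,y^*]_o,v\rangle=\langle[x,y]_{\fm},v\rangle$. Take
\[
Y=\big(1-\cos(2\pi t/T)\big)\,x^*\pm\sin(2\pi t/T)\,y^* .
\]
Since $x^*$ and $y^*$ are bounded along $\gamma_v$, formula \eqref{index} yields
\[
I_T(Y,Y)=\pm2\pi\,\omega(x^*,y^*)+O(1/T).
\]
By Lemma \ref{lindex} this is nonnegative for both signs and all $T$, which proves (i).

In (ii), periodicity provides zeros at some $t_0>0$ and at $T=t_0+1$. The field $Y$ equal to $0$ on $[0,t_0]$ and to $X^*$ on $[t_0,T]$ has $I_T(Y,Y)=0$. By Lemma \ref{lindex}, $X^*$ agrees on an interval with a Jacobi field vanishing at $0$. So $X^*_o=0$.
\end{proof}

Next we apply (J) to the geodesics near a closed one.

\begin{lemma}
\label{lsplit}
If $v\in\cL$ and $x\in\nu_v$, then
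\begin{equation}
\label{split}
\fk\cdot v=\sum_{c\in\mathbb{R}}\fk_{x+cv}\cdot v .
\end{equation}
\end{lemma}
\begin{proof}
Put $E=\fk\cdot v$ and assume that $r=\dim E>0$. For $u$ near $v$, let $F(u)\in\fm$ be the small vector with $\Exp F(u)=\Exp u$. Then
\[
F(tv)=(t-1)v,\qquad \rd F_u(W\cdot u)=W\cdot F(u),\quad W\in\fk,
\]
and consequently
\begin{equation}
\label{dF}
\rd F_{tv}(w)=\frac{t-1}{t}\,w,\qquad w\in E .
\end{equation}
By \eqref{kernel}, $D=\rd F_v$ has kernel $E$. Let $J_u$ be the Jacobi field along $\gamma_v$ with $J_u(0)=0$ and $J_u'(0)=u$. For $w\in E$, the field $J_w$ is periodic, so $0=\omega(J_u,J_w)=\langle Du,w\rangle$. Thus $D$ restricts to an automorphism of $\nu_v$, and $Dv=v$. Choose $y\in\nu_v$ with $Dy=x$.

Fix a small interval around $1$ containing no other conjugate time of $\gamma_v$. The index is locally constant when the endpoint is not conjugate. So, for small $\eps>0$, the geodesic $\gamma_{v+\eps y}$ has exactly $r$ conjugate times $t_1,\dots,t_r$ in this interval, listed with multiplicity, and they tend to $1$ as $\eps\to0$. Choose corresponding Jacobi fields $J_i$ with unit initial derivatives, mutually orthogonal when the times coincide. Along a sequence $\eps\to0$, we may assume that $J_i'(0)\to w_i\in E$ and that the coincidences among the $t_i$ do not depend on $\eps$. If $t_i\neq t_j$, then
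\[
0=\frac{\omega(J_i,J_j)}{t_j-t_i}=\Big\langle\frac{J_i(t_j)}{t_j-t_i},J_j'(t_j)\Big\rangle\longrightarrow\langle J_{w_i}'(1),J_{w_j}'(1)\rangle=\langle w_i,w_j\rangle .
\]
Hence $\{w_1,\dots,w_r\}$ is an orthonormal basis of $E$. It remains to see that each $w_i$ lies in some $\fk_{x+cv}\cdot v$.

Fix $i$, and write $t=t_i$, $u_\eps=t(v+\eps y)$ and $J_i'(0)=w^E+w^\nu\in E\oplus\nu_v$. From \eqref{dF},
\[
0=\rd F_{u_\eps}(w^E+w^\nu)=\frac{t-1}{t}\,w^E+Dw^\nu+O(|t-1|\,|w^\nu|)+O(\eps).
\]
The $\nu_v$-component gives $w^\nu=O(\eps)$, and then the $E$-component gives $t-1=O(\eps)$. Passing to a subsequence, $(t-1)/\eps\to c$, and so
\[
F(u_\eps)/\eps\longrightarrow D(y+cv)=x+cv .
\]
By \eqref{kernel} there is $W_\eps\in\fk$ such that
\begin{equation}
\label{Weps}
W_\eps\cdot u_\eps=w^E+w^\nu,\qquad W_\eps\cdot F(u_\eps)=0 .
\end{equation}
Since $\fk_v\cap\fk_y$ annihilates $u_\eps$ and $F(u_\eps)$, we may take $W_\eps$ in a fixed complement of $\fk_v\cap\fk_y$.

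Then $W_\eps$ is bounded. Otherwise, along a subsequence, $|W_\eps|\to\infty$ and $W_\eps/|W_\eps|$ tends to a nonzero element $W_0$ of that complement, with $W_0\cdot v=0$ by \eqref{Weps}. The $\nu_v$-component of $W_\eps\cdot y$ is $w^\nu/(t\eps)$, which is bounded, so $W_0\cdot y\perp\nu_v$. But $\fk_v$ preserves $\nu_v$. Hence $W_0\in\fk_v\cap\fk_y$, a contradiction.

Any limit point $W$ of $W_\eps$ now satisfies $W\cdot v=w_i$ and $W\cdot(x+cv)=0$.
\end{proof}

Condition \eqref{split} is variational completeness for the single orbit $K\cdot v$ of the isotropy representation. Di Scala and Olmos \cite{DiSOlm} deduced polarity from the same condition for all orbits. We combine their use of the eigenvectors of the shape operators with a count of critical points.

Let $\fm_0$ be the linear span of $\cL$ and $\fm_1=\fm_0^\perp$. Fix a regular vector $x\in\fm$, and let $\fa$ be the linear span of $\cL\cap\nu_x$.

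\begin{proposition}
\label{ppolar}
We have:
\begin{enumerate}
\item[{\rm (i)}] $\fk\cdot v=\fk_y\cdot v$, for all $v\in\cL$ and $y\in\fm_1$;
\item[{\rm (ii)}] $\fa=\nu_x\cap\fm_0$, $\ \fm_0=K\cdot\fa$ and $\fk\cdot\fa\perp\fa$;
\item[{\rm (iii)}] $\langle[y,z]_{\fm},w\rangle=0$, for all $y,z\in\fa\oplus\fm_1$ and $w\in\fa$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $O\subset\cL$ be a $K$-orbit and, for $y\in\fm$, let $h_y$ be the restriction of $\langle y,\cdot\rangle$ to $O$. Its critical set is $O\cap\nu_y$. At a critical point $v$, its Hessian is
\[
(W_1\cdot v,W_2\cdot v)\longmapsto-\langle W_1\cdot y,W_2\cdot v\rangle .
\]
So the Hessian acts on $\fk_{y+cv}\cdot v$ as multiplication by $c$. By Lemma \ref{lsplit}, these subspaces are the full eigenspaces. In particular, the kernel is $\fk_y\cdot v$. If $y\in\fm_1$, then $h_y=0$, and (i) follows.

If $y$ is regular, $\fk_y$ annihilates $\nu_y$, so $h_y$ is a Morse function. As $O$ is compact and the regular set is connected, the finite set $O\cap\nu_y$ has the same number of elements for all regular $y$.

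Put $C=O\cap\nu_x$. For $v\in C$ we have $\fk_x\cdot v=0$, and \eqref{split} gives
\begin{equation}
\label{tangent}
\fk\cdot v=\sum_{c\neq0}\fk_{x+cv}\cdot v=\sum_{c\neq0}\fk_{x+cv}\cdot x\subset\fk\cdot x .
\end{equation}
Hence $\nu_x\subset\nu_v$, that is, $C\subset O\cap\nu_y$ for every $y\in\nu_x$. If $y$ is also regular, the two sets have the same cardinality and so coincide. Regular vectors are dense in $\nu_x$, since they form a nonempty Zariski open subset. Therefore
\[
\max_{O}|h_y|=\max_{C}|h_y|,\qquad y\in\nu_x .
\]
It follows that a vector of $\nu_x$ orthogonal to $\fa$ is orthogonal to every orbit in $\cL$. Thus $\nu_x\cap\fm_0=\fa$. Since $\nu_x$ meets all orbits, $\fm_0=K\cdot\fa$. By \eqref{tangent}, $\fk\cdot\fa\subset\fk\cdot x\perp\fa$. This proves (ii).

For $v\in\cL\cap\nu_x$ we now have $\fa\oplus\fm_1\subset\nu_v$. These vectors $v$ span $\fa$, so (iii) follows from Proposition \ref{pbracket}(i).
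\end{proof}

\section{Simply-connected homogeneous Riemannian manifolds satisfying (J)}
\label{secfiv}

We shall use two known theorems.
\begin{enumerate}
\item[$\bullet$] (Wilking \cite[Corollary 10]{Wil}.) Let $\gamma\colon\mathbb{R}\to M$ be a geodesic in a manifold of nonnegative sectional curvature, and let $\Lambda$ be an $(n-1)$-dimensional space of normal Jacobi fields on which $\omega$ vanishes. Then $\Lambda$ is the direct sum of its subspace of parallel fields and the span of its elements having a zero.
\item[$\bullet$] (Heintze, Palais, Terng and Thorbergsson \cite{HPTT}.) A compact homogeneous Riemannian manifold which admits a hyperpolar action with a fixed point is a symmetric space. Here an isometric action of a compact group is {\it hyperpolar\/} if some closed, connected, flat submanifold meets all the orbits, and always orthogonally.
\end{enumerate}
The idea of obtaining flat sections from Wilking's work is taken from \cite{LytTho}.

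\begin{theorem}
\label{tmain}
A simply-connected homogeneous Riemannian manifold satisfies {\rm (J)} if and only if it is isometric to a product $M_c\times M_0$, where $M_c$ is a symmetric space of compact type and $M_0$ is a homogeneous Riemannian manifold without conjugate points. Either factor may be a point.
\end{theorem}
\begin{proof}
By Lemma \ref{lproduct}, such products satisfy (J). For the converse it is enough to show that, if $M$ is de Rham irreducible, satisfies (J) and has conjugate points, then it is compact and symmetric.

\smallskip
\noindent{\sf Step I:} {\it The isotropy representation is polar and irreducible, and $\fm=\fm_0$.}
Let $\mathfrak{f}$ be the space of $K$-fixed vectors in $\fm_0$, and put
\[
\fp=\sum_{v\in\cL}\fk\cdot v,\qquad \fq=\fp^\perp=\mathfrak{f}\oplus\fm_1 .
\]
By Proposition \ref{ppolar}(ii), $\mathfrak{f}\subset\fa$ and $\fp=K\cdot(\fa\cap\fp)$. For $y,z\in\fq$ and $w\in\fa\cap\fp$, Proposition \ref{ppolar}(iii) and \eqref{U} give
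\[
\langle[y,z]_{\fm},w\rangle=0,\qquad\langle \rU(w,w),y\rangle=\langle[y,w]_{\fm},w\rangle=0 .
\]
By $K$-invariance, these equalities hold for all $w\in\fp$. Moreover, $\fk_y$ annihilates $\rU(y,y)$, and it depends only on the $\fm_1$-component of $y$. So, by Proposition \ref{ppolar}(i), $\rU(y,y)$ is orthogonal to $\fk_y\cdot v=\fk\cdot v$ for every $v\in\cL$. We have verified \eqref{fol}.

Proposition \ref{pfoliation} now shows that $\fp=0$ or $\fq=0$, and Proposition \ref{pfixed} excludes the first possibility. Hence $\fm=\fm_0$ has no nonzero fixed vector, and it is polar by Proposition \ref{ppolar}(ii). It is irreducible by Proposition \ref{pirred}.

\smallskip
\noindent{\sf Step II:} {\it $M$ is compact and $\fa$ is abelian.}
A noncompact isotropy irreducible space is symmetric \cite[Proposition 7.46]{Bes}. If $M$ were noncompact it would thus be simply-connected with nonpositive curvature, and it would have no conjugate points. So $M$ and $G$ are compact. The invariant metric is unique up to scale, so it is induced by an $\Ad(G)$-invariant inner product on $\fg$. The subspace $\fa\subset T_oM$ does not depend on the reductive complement, and we now take $\fm=\fk^\perp$. Then $\gamma_v(t)=\exp(tv)\,o$, and its Jacobi operator at $o$ satisfies
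\begin{equation}
\label{normal}
\langle Ry,y\rangle=|[v,y]_{\fk}|^2+\tfrac14|[v,y]_{\fm}|^2\geqslant0 .
\end{equation}

Let $0\neq v\in\cL\cap\fa$, and let $\Lambda$ consist of the restrictions to $\gamma_v$ of the fields $X^*$, with $X\in\fk\oplus(\nu_v\cap v^\perp)$. They are normal Jacobi fields, and $\dim\Lambda=\dim\fk\cdot v+\dim\nu_v-1=n-1$. The form $\omega$ vanishes on $\Lambda$, by the definition of $\nu_v$ and Proposition \ref{pbracket}(i). By Proposition \ref{pbracket}(ii), every element of $\Lambda$ having a zero vanishes at $t=0$. Wilking's theorem then shows that each $y\in\nu_v\cap v^\perp$ is the initial value of a parallel Jacobi field. So $Ry=0$, and \eqref{normal} gives $[v,\nu_v]=0$. Since $\fa\subset\nu_v$ and the vectors $v$ span $\fa$, we get $[\fa,\fa]=0$.

\smallskip
\noindent{\sf Step III:} {\it The action of $K$ on $M$ is hyperpolar.}
The submanifold $\Sigma=\Exp\fa=\exp(\fa)\,o$ is an orbit of an abelian group of isometries, so it is flat. It is compact because $\cL\cap\fa$ spans $\fa$, and it meets all the $K$-orbits because $\fm=K\cdot\fa$. Finally, if $y,z\in\fa$ and $W\in\fk$, then at the point $\Exp y$ we have
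\[
\langle W^*,z^*\rangle=\langle\Ad(\exp(-y))W,z\rangle=\langle W,z\rangle=0 .
\]
By the theorem quoted from \cite{HPTT}, $M$ is symmetric.
\end{proof}

\section{Traceless homogeneous Riemannian manifolds}
\label{secsix}

We now determine the factor $M_0$ when the canonical trace form vanishes.

\begin{theorem}
\label{tnoconj}
A traceless homogeneous Riemannian manifold without conjugate points is locally symmetric.
\end{theorem}
\begin{proof}
By Lemma \ref{ltrace}, we may suppose that $M=G/K$ is simply-connected and de Rham irreducible, with $n\geqslant2$ and $G$ unimodular. Then $\Exp$ is a diffeomorphism and all geodesics are minimizing.

We first prove that $\fg$ is semisimple. Otherwise, let $\fb$ be a minimal nonzero abelian ideal, of dimension $r$. If $X\in\fb\cap\fk$, then $\ad_X$ is both nilpotent and semisimple. So $X$ is central, and $X=0$ by effectiveness. Thus $X\mapsto X^*_p$ is injective on $\fb$ for every $p$. For $X\in\fb$ put
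\[
\|X\|=\lim_{t\to\infty}\frac1t\,d\big(p,\exp(tX)\,p\big).
\]
The limit exists by subadditivity and does not depend on $p$. It defines an $\Ad(G)$-invariant seminorm on $\fb$, with $\|X\|\leqslant|X^*_p|$ for all $p$. Its kernel is an ideal of $\fg$, so there are two cases.

\smallskip
\noindent{\sf Case I:} {\it The seminorm is a norm.}
Choose $X$ maximizing $|X^*_o|$ subject to $\|X\|=1$. By $\Ad(G)$-invariance, the function $|X^*|$ attains its maximum at $o$. The integral curve of $X^*$ through $o$ is then a geodesic, so it is minimizing and $|X^*_o|=\|X\|$. Hence $X^*$ has constant length. Along its integral curves, which are geodesics, this implies that $\langle RY,Y\rangle=|\nabla^g_YX^*|^2$. By Lemma \ref{lflat}, $X^*$ is parallel, which contradicts irreducibility.

\smallskip
\noindent{\sf Case II:} {\it The seminorm is zero.}
The number
\[
\delta(T)=\sup\big\{d(p,\exp(X)\,p)\,:\,X\in\fb,\ |X^*_p|\leqslant T\big\}
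\]
does not depend on $p$. Expanding $X$ in a basis of $\fb$, we see that $\delta(T)/T\to0$ as $T\to\infty$.

Let $\gamma\colon[0,T]\to M$ be a unit speed geodesic. Write the orthogonal projection of $\gamma'(t)$ on the tangent space of the $\exp(\fb)$-orbit as $X(t)^*_{\gamma(t)}$, with $X(t)\in\fb$, and denote its length by $\phi(\gamma'(t))$. Thus $\phi\leqslant1$ is a $G$-invariant function on the unit tangent bundle. Put
\[
B(t)=\int_0^tX(s)\,\rd s,\qquad \sigma(t)=\exp(-B(t))\,\gamma(t).
\]
Then $|\sigma'|=(1-\phi^2)^{1/2}\leqslant1-\phi^2/2$. By Carath\'eodory's theorem,
\[
B(T)=\sum_{i=0}^rT_i\,X(t_i),\qquad 0\leqslant T_i\leqslant T,\quad 0\leqslant t_0\leqslant\dots\leqslant t_r\leqslant T .
\]
Follow $\sigma$ up to the time $t_0$, pass by a minimizing geodesic to the image of that point under $\exp(T_0X(t_0))$, follow the translate of $\sigma$ up to the time $t_1$, and continue in this way. The resulting path joins $\gamma(0)$ to $\exp(B(T))\,\sigma(T)=\gamma(T)$. Since $\fb$ is abelian, $|X(t_i)^*|\leqslant1$ on the whole $\exp(\fb)$-orbit of $\gamma(t_i)$, so each inserted geodesic has length at most $\delta(T)$. As $\gamma$ is minimizing, we obtain
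\begin{equation}
\label{shortcut}
\int_0^T\phi(\gamma'(t))^2\,\rd t\leqslant2(r+1)\,\delta(T).
\end{equation}

Up to the action of $G$, the geodesic flow is the flow of the vector field $u\mapsto-\rU(u,u)$ on $\fm$. By \eqref{U}, this field is tangent to the spheres centred at $0$, and its divergence is $\tr\ad_u=0$. Its flow therefore preserves the standard measure of the unit sphere, on which $\phi^2$ has mean value $r/n$. Averaging \eqref{shortcut} over the initial velocity gives $rT/n\leqslant2(r+1)\delta(T)$, which is false for large $T$.

\smallskip
So $G$ is semisimple. Next we show that its centre is trivial, by an argument with axes and Busemann functions as in \cite{CroSch}. A central element $z\neq e$ has constant displacement $\ell>0$. Let $Z$ be the $G$-invariant unit vector field such that the geodesic $\gamma_p$ with initial velocity $Z_p$ reaches $zp$ at time $\ell$. For an interior point $q$ of this segment, the broken geodesic from $q$ through $zp$ to $zq$ has length $\ell=d(q,zq)$. So it is smooth, and $z\gamma_p(t)=\gamma_p(t+\ell)$.

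The $1$-Lipschitz function $b(p)=\lim_{t\to\infty}\big(t-d(p,\gamma_o(t))\big)$ then satisfies $b(zp)=b(p)+\ell$. Hence it increases at unit rate along every $\gamma_p$, and its gradient is $Z$ almost everywhere. It follows that $b\circ a-b$ is a constant $\chi(a)$, for each $a\in G$. Then $\chi\colon G\to\mathbb{R}$ is a continuous homomorphism with $\chi(z)=\ell$, which is impossible for a connected semisimple group.

Thus $G$ is semisimple with trivial centre. If $\widehat K\supset K$ is a maximal compact subgroup, $M$ has the homotopy type of the closed manifold $\widehat K/K$. Since $M$ is contractible, $\widehat K=K$. So $(G,K)$ is a symmetric pair of noncompact type, and $M$ is symmetric.
\end{proof}

\begin{theorem}
\label{ttraceless}
A traceless homogeneous Riemannian manifold is locally symmetric if and only if its universal covering satisfies {\rm (J)}. In particular, if it satisfies {\rm (J)} or its isotropy action is variationally complete, then it is locally symmetric.
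\end{theorem}
\begin{proof}
If the universal covering satisfies (J), it splits as in Theorem \ref{tmain}. The factor $M_0$ is traceless by Lemma \ref{ltrace}, hence symmetric by Theorem \ref{tnoconj}. The rest follows from Lemma \ref{lproduct}.
\end{proof}

\begin{corollary}
\label{cziller}
Let $M$ be a homogeneous Riemannian manifold which is naturally reductive, traceless cyclic, $3$-symmetric or compact. If $M$ is not locally symmetric, it carries a non-isotropic Jacobi field with two zeros.
\end{corollary}
\begin{proof}
In each case $M$ is traceless. Indeed, a totally skew-symmetric torsion has zero trace, and compact groups are unimodular. On a $3$-symmetric space, $\eta^c$ is invariant under the symmetry of order three, which fixes no nonzero tangent vector.
\end{proof}

The naturally reductive case is Ziller's conjecture. The corollary also applies to the noncompact $3$-symmetric spaces with the cyclic metrics of \cite[Section 9]{GadGonOub1}.

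\begin{corollary}
A complete, locally homogeneous Riemannian manifold of finite volume satisfying {\rm (J)}, for instance one without conjugate points, is locally symmetric.
\end{corollary}
\begin{proof}
The universal covering is homogeneous \cite{Sin}. Its vector field $\xi$ is characterized by $\langle\xi,X^*\rangle=-\tr\ad_X$, for $X\in\fg$. So it is preserved by all isometries and descends to a complete vector field with constant divergence $|\xi|^2$. As the volume is finite, $\xi=0$, and Theorem \ref{ttraceless} applies.
\end{proof}

\begin{remark}
Theorems \ref{tnoconj} and \ref{ttraceless} fail for structures of type $\mathcal{S}_1\oplus\mathcal{S}_2$. Take the cyclic metric Lie group $G^{\,n}(\alpha_1,\dots,\alpha_{n-1})$ of \cite[Section 7]{GadGonOub1}, with metric $\rd u^2+\sum_i\mathrm{e}^{-2\alpha_iu}\rd x_i^2$, where the $\alpha_i$ are positive and not all equal. Its curvature operator has eigenvalues $-\alpha_i^2$ and $-\alpha_i\alpha_j$, so it is irreducible and has no conjugate points. The numbers $-\alpha_i\sum_j\alpha_j$ are Ricci eigenvalues, so it is not Einstein, and hence not symmetric. We do not classify here the nonunimodular manifolds without conjugate points.
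\end{remark}

\section{Compact Riemannian manifolds}
\label{secsev}

In the compact simply-connected case, homogeneity is a consequence of (J).

\begin{theorem}
\label{tcompact}
A compact simply-connected Riemannian manifold satisfies {\rm (J)} if and only if it is a symmetric space.
\end{theorem}
\begin{proof}
By Lemma \ref{lproduct} and Theorem \ref{tmain}, it suffices to prove that (J) implies homogeneity. Let $N$ be a principal orbit of the identity component of the isometry group, and suppose that $\dim N<n$.

The slice representations along $N$ are trivial. So a Killing field vanishing at $q\in N$ vanishes along every geodesic which leaves $q$ orthogonally to $N$. By (J), such a geodesic contains no point conjugate to $q$. On each of its initial segments, the index form is thus positive definite on the fields vanishing at both ends. When the initial point is allowed to move in $N$, the index is therefore at most $\dim N$.

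Choose a point $p$ which is not focal for $N$, and let $P$ be the space of paths from $N$ to $p$. By Morse theory, $P$ has the homotopy type of a complex of dimension at most $\dim N$. Let $j\geqslant0$ be the largest integer with $H_j(P;\mathbb{Z}_2)\neq0$. Now $P$ is the homotopy fibre of the inclusion $N\to M$, and $M$ is closed and simply-connected. In the Serre spectral sequence, the corner term
\[
E^2_{n,j}=H_n(M;\mathbb{Z}_2)\otimes H_j(P;\mathbb{Z}_2)\neq0
\]
survives. Hence $H_{n+j}(N;\mathbb{Z}_2)\neq0$, which contradicts $\dim N<n$.
\end{proof}

\begin{remark}
For noncompact manifolds, Theorem \ref{tmain} does require homogeneity. Consider $\mathbb{R}\times S^m$, $m\geqslant2$, with the metric $\rd s^2+\cosh^2\!s\;g_{S^m}$. Each geodesic lies in a totally geodesic surface $\mathbb{R}\times S^1$ of curvature $-1$, so a Jacobi field with two zeros is normal to this surface. Along the $s$-lines there are no conjugate points. Along any other geodesic, the rotations of $S^m$ provide a $2(m-1)$-dimensional space of Jacobi fields normal to the surface, that is, all of them. Thus (J) holds. However, this manifold is noncompact, it has conjugate points in the totally geodesic sphere $s=0$, and it is irreducible because its curvature operator is invertible there.
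\end{remark}

\end{document}
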